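# The order of the depinning transition in the disordered hierarchical pinning model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical behaviour of the quenched free energy $F$ of the Derrida–Hakim–Vannimenus hierarchical pinning model, for every lattice parameter $B>2$ and every disorder strength. If the quenched and annealed critical points coincide, $F$ has the annealed critical exponent. If they differ, then $F(h_c+\delta)=\exp(-(K+o(1))/\sqrt\delta)$ with $K\in(0,\infty)$. This is the essential singularity predicted by Derrida and Retaux.

## 1. Introduction

Fix $B>2$ and $\beta\ge0$. Let $\omega$ be centred, of variance one, with $M(t)=\mathbb E e^{t\omega}<\infty$ for all $t$. The hierarchical pinning model [DHV] is the recursion in law
$$R_0=\frac{e^{\beta\omega+h}}{M(\beta)},\qquad R_{n+1}=\frac{R_nR_n'+B-1}{B},$$
where a prime always denotes an independent copy. Its free energy and critical point are
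$$F(h)=\lim_n2^{-n}\,\mathbb E\log R_n,\qquad h_c=\sup\{h:F(h)=0\}.$$
One has $F(h_c)=0$ and $h_c\ge h_a:=\log(B-1)$, the annealed critical point. Put
$$\alpha=\log_2\frac{2(B-1)}B,\qquad \gamma=\frac{\log2}{\log B},\qquad B_c=2+\sqrt2 .$$

### Previous results

Giacomin, Lacoin and Toninelli [GLT1] proved the following.

* If $B<B_c$ and $M(2\beta)/M(\beta)^2\le (B/(B-1))^2-1$, then $h_c=h_a$. If this inequality is strict, $F(h_a+\delta)$ is asymptotic to the annealed free energy, which is of order $\delta^{1/\alpha}$.
* If $B>B_c$, then $h_c>h_a$ for all $\beta>0$, and $h_c-h_a\asymp\beta^{2\alpha/(2\alpha-1)}$ for small $\beta$.
* If $\omega$ is unbounded above, then $h_c>h_a$ for every $B$ once $\beta$ is large.

They later proved $h_c>h_a$ for $B=B_c$, Gaussian $\omega$ and all $\beta>0$ [GLT2]. For non-hierarchical models, sharp asymptotics of the shift are in [BL, CTT].

Much less is known about the transition itself when $h_c>h_a$. To my knowledge the best result is the smoothing inequality $F(h_c+\delta)\le C\delta^2$ of Lacoin and Toninelli [LT].

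A transition of infinite order was predicted by Tang and Chaté [TC]. Derrida and Retaux [DR] predicted the form $\exp(-K/\sqrt\delta)$ by studying the toy recursion
$$J_{k+1}=(J_k+J_k'-1)^+,\qquad J_k\in\{0,1,2,\dots\}.\tag{1.1}$$
The critical manifold of (1.1) is explicit [CEGM]. Chen, Dagard, Derrida, Hu, Lifshits and Shi [CDDHLS] proved that, under an integrability condition, its free energy is $\exp(-\delta^{-1/2+o(1)})$. The form with a constant $K$ is known for an exactly solvable continuous-time variant [HMP], and is listed as a conjecture for (1.1) in [DS]. These results do not apply to the pinning model, whose critical point is not explicit.

### New results

**Theorem 1.** Let $B>2$ and $\beta\ge0$.

**(I)** Suppose $h_c=h_a$. Then at $h=h_c$ the sequence $(R_n)$ is bounded in $L^s$ for some $s>1$, and
$$F(h_c+\delta)\asymp\delta^{1/\alpha}\qquad(\delta\downarrow0).$$

**(II)** Suppose $h_c>h_a$. Then the limit
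$$\kappa^2=\lim_{n\to\infty}n^{-2}\,\partial_h\mathbb E[R_n^\gamma\log_BR_n]\big|_{h=h_c}$$
exists in $(0,\infty)$, and, with $\kappa>0$,
$$F(h_c+\delta)=\exp\Big(-\frac{\pi\log2+o(1)}{\kappa\sqrt\delta}\Big)\qquad(\delta\downarrow0).$$
Moreover, at $h=h_c$ we have $R_n\to1$ in probability, $\mathbb ER_n^\gamma=1+(2+o(1))/n$, and $\mathbb ER_n^s\to\infty$ for every $s>\gamma$.

Part (II) applies in all the relevant and marginal cases listed above. In those cases it answers open questions (2) and (4) of [GLT1, §1.6]. Part (I) needs no second-moment condition. We also obtain new information on the location of $h_c$.

**Theorem 2.** (a) $F(h)=0$ if and only if $\mathbb ER_n^\gamma\le2$ for all $n\ge1$.

(b) If $M(s\beta)/M(\beta)^s\le(B/(B-1))^s-1$ for some $s\in(1,2]$, then $h_c=h_a$.

The case $s=2$ of (b) is the condition of [GLT1]. For Gaussian disorder and $B=9/4$ it reads $\beta^2\le0.806\ldots$, whereas $s=3/2$ gives $\beta^2\le0.925\ldots$. So the second-moment threshold is not sharp in general.

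### Inputs and method

We use two published results.

* From [GLT1, Theorems 1.1 and 1.2], together with Jensen's inequality: $F(h_a+\delta)\le C\delta^{1/\alpha}$ for $0<\delta<1$, and
$$2^{-n}\,\mathbb E\log(R_n/B)\le F(h)\le2^{-n}\big(\mathbb E\log(R_n/B)+C\big),\qquad n\ge1.\tag{1.2}$$
* From [CEGM] (see also [CDDHLS]): if $J_0$ is bounded and $\mathbb E[(J_0-1)2^{J_0}]>0$, then $\lim2^{-k}\mathbb EJ_k>0$ in (1.1).

Section 2 uses analytic continuation to find which moments stay bounded at $h_c$. Section 3 proves (I). Sections 4 and 5 give a priori bounds at and near $h_c$ in case (II). Section 6 identifies the scaling limit by Liouville's theorem, and Section 7 deduces the free energy.

Several ideas come from earlier work. Fractional moments are used in [GLT1]. Step 1 of Proposition 5 adapts a differential inequality of [CEGM]. The product $\Pi_n$, the tilted moments and the measures $\nu_n$ have counterparts for (1.1) in [CDDHLS]. The limiting profile in Section 6 was found non-rigorously in [DR]. The linearisation of the Riccati equation there is the classical one from Weyl–Titchmarsh theory.

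Constants $c,C\in(0,\infty)$ may depend on $B$, $\beta$ and the law of $\omega$. Time indices are at least $1$ unless stated otherwise.

## 2. Which moments are bounded at the critical point

Set
$$A_n=R_n/B,\quad W_n=A_nA_n',\quad b=(B-1)/B^2,\quad Z_n=\log_BR_n,\quad X_n=Z_n-1 .$$
Then $A_{n+1}=W_n+b$, $A_n\ge b$, $X_n\ge-2$ and $R_n^\gamma=2^{Z_n}$.

Let $r_0=0$ and $r_{n+1}=(r_n^2+B-1)/B$. By induction,
$$R_n\ge r_n,\qquad 0\le 1-r_n\le\varepsilon_n:=(2/B)^n.\tag{2.1}$$

The functions $m_n(s)=\mathbb EA_n^s$ are entire and satisfy
$$m_{n+1}(s)=m_n(s)^2+a_n(s),\qquad a_n(s)=\mathbb E\phi_s(W_n),\tag{2.2}$$
where
$$\phi_s(w)=(w+b)^s-w^s=s\int_w^{w+b}t^{s-1}dt,\qquad \phi_s(B^{-2})=B^{-s}(1-B^{-s}).$$

For $s\ge0$ we have $m_{n+1}(s)\ge m_n(s)^2$. So either $m_n(s)\le1$ for all $n$, or $m_n(s)$ diverges doubly exponentially. The values $s\ge0$ of the first kind form a closed interval containing $0$. Call its right endpoint $s^*(h)\in[0,\infty]$.

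**Lemma 3.** Let $s_0\in[0,1]$, $\eta>0$ and $\rho>1/2$. Suppose that $\rho\le m_n(s)\le C$ for all $s\in[s_0-\eta,s_0]$ and $n\ge n_0$. Then $s^*>s_0$.

*Proof.* For complex $|s-s_0|\le1$ and $w\ge b^2$ we have $|\phi_s(w)|\le C(1+w^{s_0})$. So the $a_n$ are uniformly bounded on this disc. By Cauchy's estimate, $|a_n(s)-a_n(s_0)|\le C|s-s_0|$ there.

Choose $\theta>0$ with $1+2\theta<2\rho$. On the set of complex sequences with $\sup_{n\ge n_0}|y_n|\le\theta$, consider the map
$$(y_n)\mapsto\Big(\frac{y_{n+1}-y_n^2-a_n(s)+a_n(s_0)}{2m_n(s_0)}\Big).$$
For $s$ in a small disc around $s_0$, it maps this set to itself and has Lipschitz constant at most $(1+2\theta)/(2\rho)<1$. Its fixed point $y_n(s)$ is holomorphic in $s$ and real for real $s$. The bounded sequence $\tilde m_n(s)=m_n(s_0)+y_n(s)$ satisfies $\tilde m_{n+1}=\tilde m_n^2+a_n$.

For real $s\le s_0$ near $s_0$,
$$m_{n+1}-\tilde m_{n+1}=(m_n+\tilde m_n)(m_n-\tilde m_n),\qquad m_n+\tilde m_n\ge2\rho-\theta>1 .$$
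Both sequences are bounded, so they coincide. By the identity theorem $m_n=\tilde m_n$ on the whole disc. Hence $m_n(s)$ is bounded for some $s>s_0$. ∎

**Proposition 4.** $F(h)=0$ if and only if $s^*(h)\ge\gamma$. If $h_c>h_a$ then $s^*(h_c)=\gamma$. If $h_c=h_a$ then $s^*(h_c)>1$.

The first assertion is Theorem 2(a), since $B^\gamma=2$.

*Proof.* If $s^*>0$, then $F=0$ by Jensen's inequality.

Conversely, suppose $F=0$. By (1.2), $\mathbb E\log A_n\le0$, so $1\le m_n(s)\le1/b$ on $[-1,0]$. Lemma 3 gives $s^*>0$. If $s^*<\gamma$, then on $[0,s^*]$ we have $m_n(s)\ge(r_n/B)^{s^*}\to B^{-s^*}>1/2$. This contradicts Lemma 3 with $s_0=s^*$.

Now fix $s_1\in(\gamma,1)$. For $s\in[s_1,1]$ the function $\phi_s$ is nonincreasing and uniformly Lipschitz on $[b^2,\infty)$. By (2.1), for every $h$,
$$a_n(s)\le B^{-s_1}(1-B^{-s_1})+C\varepsilon_n,$$
and the first term is less than $1/4$. So there are $\rho>1/2$ and $n_0$ such that $\rho^2+a_n(s)<\rho$ for all such $s$, all $h$ and all $n\ge n_0$.

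Suppose that $m_n(s)<\rho$ at $h_c$ for some $n\ge n_0$ and $s\in[s_1,1]$. By continuity the same holds at some $h>h_c$, and the inequality then persists at all later times. This gives $F(h)=0$, which is absurd. Therefore, at $h_c$, $m_n\ge\rho$ on $[s_1,1]$ for $n\ge n_0$.

Since $s_1$ is arbitrary, Lemma 3 shows that $s^*(h_c)\notin(\gamma,1]$. Finally, $s^*(h)\ge1$ if and only if $\mathbb ER_n$ is bounded, that is, if and only if $h\le h_a$. ∎

## 3. Proof of Theorem 1(I)

Take $h=h_c=h_a$ and put $\lambda=2^\alpha>1$, so that $\mathbb EA_n=\lambda/2$. By Proposition 4, $(A_n)$ is bounded in $L^s$ for some $s>1$.

Let $\hat P_n$ be the law of $\log A_n$ under the probability $(2A_n/\lambda)\,d\mathbb P$, and let $d_n$ be its mean. These laws live on $[\log b,\infty)$ and have a uniformly bounded exponential moment. Put $\eta=\frac13\log\lambda$.

**Claim.** There is $n_0$ such that, for every $k$, some $n\in[1,n_0]$ satisfies $d_k+\dots+d_{k+n-1}\le\eta n$.

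*Proof.* Suppose this fails for a pair $(k,n_0)$. The constants below depend on neither $k$ nor $n_0$.

Since $d_k>\eta$, Hölder's inequality gives $\mathbb P(\log A_k\ge\eta/2)\ge c_0>0$. Since $A_{n+1}\ge A_nA_n'$, it follows that
$$\mathbb P(\log A_{k+i}\ge2^{i-1}\eta)\ge c_0^{2^i}.$$

Choose $L$ so that, for all $j$, $\hat P_j((-\infty,L])\ge\lambda^{-1/2}$ and $\hat P_j$ conditioned on $(-\infty,L]$ has mean at least $d_j-\eta/2$. Let $S_n$ be the random walk whose independent steps have these conditioned laws, for $j=k+i,k+i+1,\dots$. Its steps are bounded, and $\mathbb ES_n\ge\eta n/2-Ci$ for $n\le n_0-i$. By Hoeffding's inequality and a union bound, there is $C_1$ such that
$$\mathbb P\big(S_n\ge-C_1(i+1)\text{ for all }n\le n_0-i\big)\ge1/2 .$$
Fix $i$ with $2^{i-1}\eta-C_1(i+1)>L$. We may assume $n_0>i$.

Consider the binary tree that computes $A_{k+n_0}$. Call a vertex at level $k+i$ *good* if:

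* its value of $\log A$ is at least $2^{i-1}\eta$;
* the siblings along its path to the root have $\log A\le L$;
* the partial sums of these sibling values are all at least $-C_1(i+1)$.

All vertices on the path of a good vertex have $\log A>L$. So two such paths cannot merge, and there is at most one good vertex. If there is one, $A_{k+n_0}$ is at least the product of the values $A$ of the siblings along its path. Summing over the vertices at level $k+i$,
$$\frac\lambda2\ge2^{n_0-i}\,c_0^{2^i}\Big(\frac\lambda2\,\lambda^{-1/2}\Big)^{n_0-i}\frac12=\frac12\,c_0^{2^i}\lambda^{(n_0-i)/2}.$$
This is false for large $n_0$. ∎

The claim gives $\sum_{j=k}^{k+n-1}d_j\le\eta n+C$ for all $k,n$. For $s>1$ near $1$ we also have $\log(2m_j(s))\le\log\lambda+(s-1)d_j+C(s-1)^2$. So we can fix $s\in(1,2)$ such that
$$\prod_{j=k}^{k+n-1}2m_j(s)\le C\lambda^{n(1+s)/2},\qquad\sup_n m_n\Big(\frac s{2-s}\Big)\le1.\tag{3.1}$$

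Let $D_n=\partial_hA_n>0$. Then $D_{n+1}=D_nA_n'+D_n'A_n$ and $\mathbb ED_n=\lambda^{n+1}/2$. By the inequality $(x+y)^s\le x^s+y^s+2(xy)^{s/2}$ and Hölder's inequality,
$$\mathbb ED_{n+1}^s\le2m_n(s)\,\mathbb ED_n^s+2\big(\mathbb E(D_nA_n)^{s/2}\big)^2\le2m_n(s)\,\mathbb ED_n^s+C\lambda^{sn}.$$
With (3.1) this gives $\mathbb ED_n^s\le C\lambda^{sn}$. By the Paley–Zygmund inequality, $\mathbb P(D_n\ge c\lambda^n)\ge c$.

Since $A_n$ is convex in $h$, we have $A_n(h_c+\delta)\ge\max(b,\delta D_n)$. Hence $\mathbb E\log A_n(h_c+\delta)\ge1$ as soon as $\delta\lambda^n$ exceeds a large constant. For the first such $n$, (1.2) gives $F(h_c+\delta)\ge2^{-n}\ge c\delta^{1/\alpha}$. The matching upper bound is the annealed one. ∎

## 4. The critical system

From now until the end of the proof of Theorem 1 we assume $h_c>h_a$. For any $h$, define
$$G_n(z)=\mathbb E[R_n^\gamma e^{zX_n}]=2m_n\Big(\gamma+\frac z{\log B}\Big),\qquad u_n(z)=G_n(z)-1,\qquad g_{j,n}=\mathbb E[R_n^\gamma X_n^j].$$
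Write $G_n=G_n(0)$ and $u_n=u_n(0)$, and set
$$\Pi_n=\prod_{k=1}^{n-1}G_k,\qquad\bar u_n=u_n+3\varepsilon_n,\qquad e_n=\mathbb E\min(|R_nR_n'-1|,1).$$
By (2.1), $\mathbb E|R_n^\gamma-1|+\varepsilon_n\le\bar u_n$, and hence $e_n\le C\bar u_n$. Also by (2.1), $\Pi_k\ge c\Pi_n$ for $k\ge n$, and $\Pi_n$ has a limit in $(0,\infty]$.

With $s=\gamma+z/\log B$, equation (2.2) becomes
$$u_{n+1}(z)=u_n(z)+\tfrac12u_n(z)^2-\tfrac12(1-e^{-z})^2-V_n(z),\tag{4.1}$$
where $V_n(z)=2\,\mathbb E[\phi_s(B^{-2})-\phi_s(W_n)]$.

Fix $z_0\in(0,1]$ so small that $0<\operatorname{Re}s<1$ for $|z|\le2z_0$. For these $s$, the functions $\phi_s$ are uniformly bounded and Lipschitz on $[b^2,\infty)$. Hence
$$|V_n(z)|\le Ce_n\qquad(|z|\le2z_0).\tag{4.2}$$
For real $s$, $\phi_s$ has a strictly negative derivative, so $V_n(z)\ge ce_n-C\varepsilon_n$ by (2.1). Thus
$$u_{n+1}(z)+ce_n\le u_n(z)+\tfrac12u_n(z)^2+C\varepsilon_n\qquad(-z_0\le z\le z_0).\tag{4.3}$$
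These bounds are uniform in $h$. Differentiating (4.1) at $0$ and using (4.2) gives
$$\begin{aligned}
g_{1,n+1}&=G_ng_{1,n}+O(e_n),\\
g_{2,n+1}&=G_ng_{2,n}+g_{1,n}^2-1+O(e_n),\\
g_{3,n+1}&=G_ng_{3,n}+3g_{1,n}g_{2,n}+3+O(e_n),\\
g_{4,n+1}&=G_ng_{4,n}+4g_{1,n}g_{3,n}+3g_{2,n}^2+O(1).
\end{aligned}\tag{4.4}$$

**Proposition 5.** At $h=h_c$,
$$\Pi_n\asymp n^2,\qquad|u_n|+|g_{1,n}|\le C/n,\qquad g_{2,n}\le Cn,$$
and $g_{3,n}/\Pi_n$ has a limit in $(0,\infty)$. Moreover, for some $c_1>0$ and all large $n$,
$$\mathbb E[R_n^\gamma;\,X_n\ge c_1n]\ge c/n.\tag{4.5}$$

*Proof.* By Proposition 4, $G_n\le2$, and $G_n(z)$ is unbounded in $n$ for each $z>0$.

**Step 1: $g_{1,n}\le C\varepsilon_n$.** For $s\in[\gamma/2,\gamma]$ let $\zeta(s)=\partial_s\log\phi_s(B^{-2})$. Then $\zeta\ge0$ and $\zeta(\gamma)=0$. The quantity
$$\partial_s\log\phi_s(w)=\frac1s+\frac{\int_w^{w+b}t^{s-1}\log t\,dt}{\int_w^{w+b}t^{s-1}dt}$$
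increases with $w$. With (2.1) this gives $\partial_sa_n-\zeta a_n\ge-C\varepsilon_n$. So $\Delta_n=\partial_sm_n-\zeta m_n$ satisfies
$$\Delta_{n+1}=2m_n\Delta_n+\zeta m_n^2+\partial_sa_n-\zeta a_n\ge2m_n\Delta_n-C\varepsilon_n .$$
For fixed $s<\gamma$ the sequence $\Delta_k$ is bounded, because $m_k(\gamma)\le1$. On the other hand $\prod_{j=n}^{k-1}2m_j(s)\ge c(2B^{-s})^{k-n}\to\infty$. Dividing by this product and letting $k\to\infty$ gives $\Delta_n\le C\varepsilon_n$, with $C$ independent of $s$. Now let $s\uparrow\gamma$.

Since $X_n\ge-2$, it follows that $\mathbb E[R_n^\gamma|X_n|]\le C$.

**Step 2: $\Pi_n\to\infty$.** Otherwise $\sum\bar u_k<\infty$. For $0<z\le z_0$ let $y_k=G_k(z)-G_k$. By (4.1),
$$y_{k+1}=\tfrac12(G_k(z)+G_k)\,y_k-\tfrac12(1-e^{-z})^2+O(ze_k).$$
Note that $1-e^{-z}\ge z/2$. Treating the two signs of $y_k$ separately, we see that $y_k\le z/2$ implies $y_{k+1}^+\le y_k^++Cz\bar u_k$.

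Choose $n$ with $g_{1,n}<1/4$ and $C\sum_{k\ge n}\bar u_k<1/4$. Then choose $z>0$ so small that $y_n\le z/4$. We get $y_k\le z/2$ for all $k\ge n$, so $G_k(z)$ is bounded. This is a contradiction.

**Step 3: $|g_{1,n}|\le C\bar u_n$.** By (4.3), $ce_k\le G_ku_k-u_{k+1}+C\varepsilon_k$. Divide by $\Pi_{k+1}$ and sum over $k\ge n$; the first two terms on the right telescope. Since $g_{1,k}/\Pi_k\to0$, (4.4) gives
$$\frac{|g_{1,n}|}{\Pi_n}\le C\sum_{k\ge n}\frac{e_k}{\Pi_{k+1}}\le\frac{C\bar u_n}{\Pi_n}.$$

**Step 4: $g_{2,n}$ is unbounded.** Suppose it is bounded. For $L\ge1$ and $-1\le Z\le L$ we have $2^Z|Z|\le CL|2^Z-1|$. Therefore
$$1-C\bar u_n\le G_n+g_{1,n}=\mathbb E[2^{Z_n}Z_n]\le CL\bar u_n+C/L .$$
Taking $L$ large gives $u_n\ge c$ for large $n$. By convexity, $G_n(z)\ge G_n+zg_{1,n}\ge1+c/2$ on a fixed interval $[-\eta,0]$. Lemma 3 then gives $s^*>\gamma$, a contradiction.

**Step 5: $g_{3,n}/\Pi_n$ converges.** Let $x_n=(g_{3,n}+33)^{1/2}$. Since $X_n\ge-2$ and $G_n\le2$, we have $x_n^2\ge1+\mathbb E[R_n^\gamma|X_n|^3]$. By Cauchy–Schwarz, $g_{2,n}\le Cx_n$. In particular $x_n$ is unbounded. By (4.4),
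$$x_{n+1}^2=G_nx_n^2+3g_{1,n}g_{2,n}+3+O(\bar u_n).\tag{4.6}$$
Step 3 gives $x_{n+1}^2\ge G_nx_n^2-C\bar u_nx_n$, and hence $x_{n+1}\ge\sqrt{G_n}\,x_n-C\bar u_n$.

Since $\bar u_k\le3(\sqrt{G_k}-1)+C\varepsilon_k$, telescoping gives $\sum_{k\ge n}\bar u_k\Pi_{k+1}^{-1/2}\le C\Pi_n^{-1/2}$. Thus
$$x_k/\sqrt{\Pi_k}\ge(x_n-C)/\sqrt{\Pi_n}\qquad(k\ge n).$$
As $x_n$ is unbounded and $\Pi_n\to\infty$, the ratio $x_n^2/\Pi_n$ has a limit in $(0,\infty]$.

To see that the limit is finite, note that $g_{2,n+1}\le G_ng_{2,n}-1+C_2\bar u_n$ for some $C_2$. So the positive sequence $T_n=(g_{2,n}+C_2)/\Pi_n$ satisfies, for large $n$,
$$T_{n+1}\le T_n-\frac1{2\Pi_{n+1}}.\tag{4.7}$$
Hence $\sum1/\Pi_n<\infty$. By (4.6) and Step 1,
$$x_{n+1}^2/\Pi_{n+1}\le(1+C\varepsilon_n)\,x_n^2/\Pi_n+C/\Pi_{n+1},$$
so the limit is finite.

**Step 6: orders of magnitude.** We now have $g_{2,n}\le C\sqrt{\Pi_n}$, so $T_n\le C\Pi_n^{-1/2}$. Then (4.7) gives $T_{n+1}\le T_n-cT_n^2$, whence $T_n\le C/n$. Summing (4.7) between $n/2$ and $n$ gives $\Pi_n\ge cn^2$.

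By (4.4), $g_{4,n+1}\le G_ng_{4,n}+C\Pi_n$, so $g_{4,n}\le Cn\Pi_n$. For large $n$, Cauchy–Schwarz gives
$$c\Pi_n^2\le g_{3,n}^2\le g_{2,n}\,g_{4,n}\le Cn\Pi_n\,g_{2,n}\le Cn\Pi_n^{3/2}.$$
Therefore $\Pi_n\asymp n^2$, $g_{2,n}\asymp n$ and $g_{4,n}\le Cn^3$ for large $n$.

For small $c_1$ and large $n$, the bound $\mathbb E[R_n^\gamma|X_n|]\le C$ gives $\mathbb E[R_n^\gamma X_n^2;X_n\ge c_1n]\ge g_{2,n}/2$. Cauchy–Schwarz and the bound on $g_{4,n}$ then give (4.5).

Finally put $\tilde u_k=u_k+1/k$. For large $k$, (4.3) gives $0<\tilde u_{k+1}\le\tilde u_k+\tilde u_k^2$, so $1/\tilde u_k\le1/\tilde u_{k+1}+1$. Hence, for large $n$,
$$\log(1+n\tilde u_n/2)\le\sum_{n/2\le k\le n}\frac1{1/\tilde u_n+n-k}\le\sum_{n/2\le k\le n}\tilde u_k\le C,$$
where the last inequality uses $\Pi_n\asymp n^2$. So $\bar u_n\le C/n$, and Step 3 gives the bound on $g_{1,n}$. ∎

In particular $\mathbb E|R_n^\gamma-1|\to0$, so $R_n\to1$ in probability at $h_c$.

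## 5. Perturbing the critical system

For real $N\ge1$ let $I_N=[h_c,h_c+N^{-2}]$.

**Proposition 6.** There are $t_0\in(0,1]$ and $w_\infty\in(0,\infty)$ with the following properties.

(a) Uniformly in $N$, $h\in I_N$ and $n\le t_0N$,
$$\Pi_n\asymp n^2,\qquad|u_n|\le\frac Cn,\qquad|g_{1,n}|\le C\Big(\frac1n+\frac nN\Big),\qquad g_{2,n}\le Cn .$$

(b) At $h_c$, $\partial_hG_n=O(n)$ and $\partial_hg_{1,n}/\Pi_n\to\gamma w_\infty$.

(c) For $0<t\le t_0$ and $n=\lfloor Nt\rfloor$,
$$\limsup_{N\to\infty}\big|g_{1,n}(h_c+N^{-2})-\gamma w_\infty N^{-2}\,\Pi_n(h_c)\big|\le Ct^3 .$$

*Proof.* **A killed random walk.** Let $K_n=\partial_h\log R_n\in(0,2^n]$. Define positive measures on $[-2,\infty)$ by
$$\mu_n(f)=\frac{\mathbb E[R_n^\gamma f(X_n)]}{G_n},\qquad\nu_n(f)=\frac{\mathbb E[K_nR_n^\gamma f(X_n)]}{\Pi_n}.$$
Then $\mu_n$ is a probability measure, and
$$\partial_hg_{j,n}=\Pi_n\,\nu_n\big(\gamma x^j+jx^{j-1}/\log B\big).\tag{5.1}$$
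From $K_{n+1}=(K_n+K_n')W_n/(W_n+b)$ and symmetry,
$$\nu_{n+1}(f)=\int\sigma(y)\,f(\tau(y))\,(\nu_n*\mu_n)(dy),\tag{5.2}$$
where $\sigma(y)=(1+bB^{-y})^{\gamma-1}$ and $\tau(y)=\log_B(B^y+b)$.

On $y\ge-4$ we have $1-\sigma(y)\asymp\tau(y)-y\asymp B^{-y}$. So we can fix $L\ge5$ with
$$\sigma(y)\Big(\frac{\tau(y)+L}{y+L}\Big)^2\le1\qquad(y\ge-4).$$
Consequently
$$\nu_{n+1}(f)\le(\nu_n*\mu_n)(f)\tag{5.3}$$
holds for $f=(x+L)^2$, and for every concave increasing $f$ with $f(-L)=0$.

Put $q_n=\nu_n(1)$, which is nonincreasing in $n$, and $w_n=\nu_n(x+L)$, $d_n=\mu_n(x)$.

**Induction hypothesis.** Let $n\le t_0N$, and assume that for all $h\in I_N$,
$$|g_{j,k}(h)-g_{j,k}(h_c)|\le k^j/N\qquad(j=0,1,2;\ k<n).\tag{5.4}$$
We will deduce the same bound for $k=n$. The constants below do not depend on $n$, $N$, $h$, or on the small number $t_0$.

By Proposition 5 and (5.4), for $k<n$,
$$G_k\le3,\qquad|d_k|\le C(1/k+k/N),\qquad\mu_k(x^2)\le Ck,$$
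and for $k\le n$,
$$1\le\Pi_k(h)/\Pi_k(h_c)\le e^{Ck/N}.\tag{5.5}$$
The left side of (4.5) increases with $h$. So $\mu_k([c_1k,\infty))\ge c/k$ for large $k<n$.

**Survival estimate.** The function $e^{-y}-1+y$ is nonnegative, and bounded away from $0$ for $y\ge c_1$. Hence there are $c_2>0$ and $n_1$ such that, if $t_0$ is small and $n_1\le l\le k<2l\le n$,
$$\mu_k(e^{-x/l})-1\ge(2c_2-|d_k|)/l\ge c_2/l .$$
Apply (5.3) to $f(x)=l(1-e^{-(x+L)/l})\le x+L$. This gives
$$\nu_{k+1}(f)\le\nu_k(f)-c_2\,\nu_k(e^{-(x+L)/l})=\nu_k(f)-c_2\big(q_k-\nu_k(f)/l\big).$$
In particular $\nu_k(f)\le w_l$. Summing over $l\le k<2l$ gives $q_{2l}\le Cw_l/l$. Therefore, for $n_1\le l\le k\le n$,
$$kq_k\le C\big(lq_l+\max_{l\le j\le k}w_j\big).$$
By (5.3), $w_{k+1}\le w_k+|d_k|q_k$. Since $\sum_{k<n}|d_k|/k\le C$, Gronwall's inequality yields
$$w_k+kq_k\le C(w_l+lq_l)\qquad(n_1\le l\le k\le n).\tag{5.6}$$

Next, (5.2) and $\tau(y)\ge y$ give
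$$w_{k+1}\ge w_k+d_kq_k-(\nu_k*\mu_k)\big((1-\sigma(y))(y+L)\big).$$
Splitting at $y=\sqrt k$, we have $(1-\sigma(y))(y+L)\le C\sqrt k\,(1-\sigma(y))+Ck^{-2}$. Also $(\nu_k*\mu_k)(1-\sigma)=q_k-q_{k+1}$. Thus
$$|w_{k+1}-w_k|\le(|d_k|+Ck^{-2})\,q_k+C\sqrt k\,(q_k-q_{k+1}).$$
Sum this using (5.6), treating the last term on dyadic blocks. We obtain
$$|w_k-w_l|\le C(w_l+lq_l)\big(l^{-1/2}+k/N\big)\qquad(n_1\le l\le k\le n).\tag{5.7}$$
The proofs of (5.6) and (5.7) apply to any positive measures on $[-2,\infty)$, with finite mass and first moment, that obey (5.2) from time $l$ onwards.

**Closing the induction.** For $k\le n_1$, the moments of $\nu_k$ are bounded uniformly in $h\in I_1$. So (5.6) gives $w_k\le C$ and $q_k\le C/k$ for $k\le n$. By (5.3),
$$\nu_{k+1}((x+L)^2)-\nu_k((x+L)^2)\le2d_kw_k+\mu_k(x^2)\,q_k\le C .$$
Now (5.1) gives $|\partial_hg_{j,n}|\le Cn^{j+1}$ on $I_N$ for $j=0,1,2$. Integrating in $h$ gives (5.4) for $k=n$, provided $Ct_0\le1$. This proves (a).

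**The limit of $w_k$.** At $h=h_c$ we may let $N\to\infty$ in (5.6) and (5.7). So $q_k\le C/k$ for all $k$, and $w_k$ converges to a finite limit $w_\infty$.

To see that $w_\infty>0$, recall that $h_c>h_a$, so $\mathbb ER_l$ grows doubly exponentially. Hence, for large $l$, the restriction $\tilde\nu_l$ of $\nu_l$ to $[l,\infty)$ is nonzero. Evolve it by (5.2) to obtain measures $\tilde\nu_k\le\nu_k$. Since $l\tilde q_l\le\tilde w_l$, (5.7) gives
$$w_k\ge\tilde w_k\ge\tilde w_l\,(1-Cl^{-1/2})\qquad(k\ge l).$$
Taking $l$ large shows $w_\infty>0$.

By (5.1), $\partial_hG_n=\gamma\Pi_nq_n$ and $\partial_hg_{1,n}=\Pi_n(\gamma w_n+O(q_n))$. This proves (b).

For fixed $l$, $w_l$ is continuous in $h$. In (5.7) let $N\to\infty$ and then $l\to\infty$. For $n=\lfloor Nt\rfloor$ this gives
$$\limsup_{N\to\infty}\,\sup_{h\in I_N}|w_n(h)-w_\infty|\le Ct .$$
Integrate $\partial_hg_{1,n}$ over $I_N$, using (5.5) and $g_{1,n}(h_c)\to0$. This proves (c). ∎

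**Lemma 7.** There is $c_3>0$ such that $|G_n(z)-G_n|\le C|z|$ for $h\in I_N$, $n\le t_0N$ and complex $|z|\le c_3/n$.

*Proof.* Take $c_3\le z_0$. Put $y_k=G_k(z)-G_k$ and $\xi_k=y_k-g_{1,k}z-g_{2,k}z^2/2$. Subtracting from (4.1) its Taylor polynomial of degree two gives
$$\xi_{k+1}=G_k\xi_k+\tfrac12\big(y_k^2-g_{1,k}^2z^2\big)+O(|z|^3),\qquad\xi_1=O(|z|^3).$$
Suppose $|\xi_k|\le k|z|^2$ for $k<l$, where $l\le n$. By Proposition 6(a), $|y_k-g_{1,k}z|\le Ck|z|^2$ for these $k$, and so
$$\frac{|\xi_l|}{\Pi_l}\le C|z|^3\Big(1+\sum_{k<l}\Big(\frac1{k^2}+\frac{|g_{1,k}|}k+|z|\Big)\Big)\le C|z|^3 .$$
Thus $|\xi_l|\le Cl^2|z|^3\le l|z|^2$ if $c_3$ is small. By induction $|\xi_n|\le n|z|^2$, and the lemma follows. ∎

## 6. The scaling limit

Let $h=h_c+\theta N^{-2}$ with $\theta\in\{0,1\}$. For $t>0$ and $n=\lfloor Nt\rfloor$, set
$$U_N(t,p)=N\,u_n(-p/N).$$
Define a positive measure on $(0,\infty)$ by $\Gamma_n(dx)=(\log2)\,2^x\,\mathbb P(Z_n>x)\,dx$. Since $Z_n\ge-C\varepsilon_n$, Fubini's theorem gives, for bounded $z$,
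$$G_n(z)=e^{-z}\Big[1+\Big(1+\frac z{\log2}\Big)\int e^{zx}\,\Gamma_n(dx)+O(\varepsilon_n)\Big].$$
So, locally uniformly in $t>0$ and $p\in\mathbb C$, as $N\to\infty$,
$$U_N(t,p)=p+o(1)+(1+o(1))\,N\int e^{-px/N}\,\Gamma_n(dx).\tag{6.1}$$

**Proposition 8.** At $h_c$ we have $nu_n\to2$, and the limit $\kappa^2$ of Theorem 1 exists in $(0,\infty)$. Let $\ell(t)=2\kappa\cot(\kappa t)$. For $\theta=1$, $0<t<\pi/\kappa$ and real $p>\max(0,-\ell(t))$,
$$\lim_{N\to\infty}U_N(t,p)=p+\frac{\ell(t)^2+4\kappa^2}{p+\ell(t)}.\tag{6.2}$$

*Proof.* Fix $\theta$ and a real $P>0$. Call $T\ge t_0$ *admissible* if
$$\limsup_{N\to\infty}\,\sup_{t_0\le t\le T}U_N(t,P)<\infty .$$
By (6.1) and Proposition 6(a),
$$P-o(1)\le U_N(t,P)\le P+U_N(t,0)+o(1)\qquad(0<t\le t_0),\tag{6.3}$$
and $t_0$ is admissible. Fix an admissible $T$. Constants may now depend on $P$ and $T$.

**Step 1: compactness.** On each interval $[a,T]$ with $a>0$, $U_N(\cdot,P)$ is bounded for large $N$. By (4.3), $U_N(t,P)-C_a\lfloor Nt\rfloor/N$ is nonincreasing there. Summing (4.3) also gives
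$$\sum_{aN\le n<\lfloor TN\rfloor}e_n\le C_a/N.\tag{6.4}$$
By Helly's theorem, every sequence $N\to\infty$ has a subsequence along which $U_N(t,P)$ converges on $(0,T]$ to some $Q(t)\ge P$.

For $a\le t_0$, Proposition 6(a) gives
$$\int_a^{t_0}U_N(t,0)\,dt=\log\frac{\Pi_{\lfloor Nt_0\rfloor}}{\Pi_{\lfloor Na\rfloor}}+o(1)\le2\log\frac1a+C+o(1).$$
With (6.3) this yields
$$\int_a^TQ(t)\,dt\le2\log(1/a)+C.\tag{6.5}$$

Let $v_N(t,p)=U_N(t,p)-U_N(t,P)$ and $t(p)=\min\big(t_0,\,c_3/(|p|+P)\big)$. Consider the region
$$\mathcal D=\{(t,p):\ 0<t<T,\ \text{and }\operatorname{Re}p>P\text{ or }t<t(p)\}.$$
The functions $v_N$ are holomorphic in $p$ and locally uniformly bounded on $\mathcal D$. For $\operatorname{Re}p>P$ this follows from (6.1). For $t<t(p)$, Lemma 7 gives $|v_N|\le C(|p|+P)$.

By (4.1) and (4.2), for $t=n/N$ and locally uniformly on $\mathcal D$,
$$v_N(t+\tfrac1N,p)-v_N(t,p)=\frac1N\Big[U_N(t,P)\,v_N+\frac{v_N^2}2-\frac{p^2-P^2}2+o(1)\Big]+O(e_n).$$
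The last terms have vanishing sum by (6.4). By the theorems of Arzelà–Ascoli and Montel, along a further subsequence $v_N\to v$ locally uniformly on $\mathcal D$. The limit is holomorphic in $p$, locally Lipschitz in $t$, and for almost every $t$,
$$\dot v=Qv+\tfrac12v^2-\tfrac12(p^2-P^2).\tag{6.6}$$
By (6.1), $|v+Q-p|\le Q-P$ for $\operatorname{Re}p>P$, and $v+Q-p\ge0$ for real $p>P$. In particular,
$$\operatorname{Re}v\ge\operatorname{Re}p-2Q\quad(\operatorname{Re}p>P),\qquad v\ge p-Q\quad(p>P\text{ real}).\tag{6.7}$$

**Step 2: Liouville's theorem.** On $\mathcal D$ define
$$\Phi(t,p)=\exp\Big(-\frac12\int_0^tv(r,p)\,dr\Big).$$
By (6.6), $\Phi$ solves the linear equation
$$\ddot\Phi=Q\dot\Phi+\tfrac14(p^2-P^2)\Phi.\tag{6.8}$$
For $p$ in any bounded disc, $\Phi$ and $\dot\Phi$ are defined and holomorphic in $p$ at all small times. Solving (6.8) forward extends $\Phi$ to $(0,T)\times\mathbb C$, as an entire function of $p$. Note that $\Phi(t,P)=1$.

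Fix $t\in(0,T)$, let $|p|$ be large, and put $a=t(p)/2\asymp1/|p|$ and $\Psi=2\dot\Phi/p$. Since $|v|\le C|p|$ on $(0,a]$, we have $|\Phi(a,p)|+|\Psi(a,p)|\le C$. Equation (6.8) reads
$$\dot\Phi=\frac p2\Psi,\qquad\dot\Psi=\frac p2\Phi+Q\Psi-\frac{P^2}{2p}\Phi .$$
Hence
$$\frac d{dt}\big(|\Phi|^2+|\Psi|^2\big)\le\big(|\operatorname{Re}p|+2Q+C\big)\big(|\Phi|^2+|\Psi|^2\big).$$
By (6.5), $|\Phi(t,p)|\le C|p|^2e^{|\operatorname{Re}p|\,t/2}$. Therefore the entire function
$$E(p)=e^{(p-P)t/2}\,\Phi(t,p)$$
is $O(|p|^2)$ on $\operatorname{Re}p\le P$.

On $\operatorname{Re}p>P$, integrate (6.7) over $[a,t]$ and use (6.5). This gives $E(p)=O(|p|^2)$ there as well, and $0<E(p)\le Cp$ for large real $p$.

By Liouville's theorem $E$ is a polynomial, and the last bound shows that its degree is at most one. Thus
$$\Phi(t,p)=e^{-(p-P)t/2}\big(1+\chi(t)(p-P)\big),$$
where $\chi\ge0$, $\chi(0+)=0$, and $\dot\chi$ is locally Lipschitz.

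**Step 3: solving the equation.** Substitute this expression into (6.8) and compare the coefficients of $(p-P)^2$ and of $p-P$. Almost everywhere,
$$\dot\chi=\tfrac12(Q-P)\chi,\qquad\ddot\chi=(Q-P)\big(\dot\chi-\tfrac12\big)+P\dot\chi.\tag{6.9}$$
By the first equation, either $\chi\equiv0$ or $\chi>0$ on $(0,T)$. If $\chi\equiv0$, then $v=p-P$ and $\partial_pv=1$. But for small $t$,
$$-\partial_pv(t,0)=\lim_Ng_{1,\lfloor Nt\rfloor},\tag{6.10}$$
which is $O(t)$ by Proposition 6(a). Hence $\chi>0$.

Set $\ell=1/\chi-P$; Step 4 identifies this function with the one in the statement. Then $\ell(0+)=\infty$, and (6.9) gives $\ddot\ell=-\ell\dot\ell$. So for some real constant $\Omega$,
$$-2\dot\ell=\ell^2+4\Omega,\qquad\ell(t)\sim2/t\quad(t\downarrow0).$$
The identity $Q=P+2\dot\chi/\chi$ holds almost everywhere. It then holds everywhere on $(0,T)$, because its right side is continuous and $Q(t)-C_at$ is monotone on $[a,T]$. Using $v=-2\dot\Phi/\Phi$, we find that on $\mathcal D$, and also for $p=P$,
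$$\lim_NU_N(t,p)=Q+v=p+\frac{\ell^2+4\Omega}{p+\ell}.\tag{6.11}$$
By (6.10),
$$\lim_Ng_{1,\lfloor Nt\rfloor}=4\Omega/\ell(t)^2=\Omega t^2+o(t^2)\qquad(t\downarrow0).\tag{6.12}$$

**Step 4: the value of $\Omega$.** First take $\theta=0$. Then $g_{1,n}\to0$, so $\Omega=0$ and $\ell=2/t$ for every subsequence. Hence (6.11) holds as $N\to\infty$. At a small fixed $t$, its value and its third derivative at $p=0$ give
$$nu_n\to2,\qquad g_{3,n}/n^2\to3/2\qquad\text{at }h_c .$$
By Proposition 5, $\Pi_n(h_c)/n^2$ therefore has a limit $\Pi_*\in(0,\infty)$. Since $\mathbb E[R_n^\gamma Z_n]=G_n+g_{1,n}$, Proposition 6(b) shows that $\kappa^2$ exists and equals $\gamma w_\infty\Pi_*$.

Now take $\theta=1$. Proposition 6(c) and (6.12) give $\Omega=\kappa^2$, and so $\ell(t)=2\kappa\cot(\kappa t)$. This does not depend on the subsequence. Thus (6.2) holds for $p=P$ and all $t<T$.

**Step 5: extension in time.** Let $\theta=1$. Let $T^*$ be the supremum of the admissible times, and let $t_P\in(0,\pi/\kappa)$ solve $\ell(t_P)=-P$.

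Suppose $T^*<t_P$. Then $\lim_NU_N(t,P)$ stays bounded as $t\uparrow T^*$. By (4.3), from any such $t$ the quantity $U_N(\cdot,P)$ stays bounded for a further time $c>0$ that does not depend on $t$. This produces an admissible time larger than $T^*$, a contradiction.

So $T^*\ge t_P$. Since $P>0$ was arbitrary, (6.2) follows. ∎

## 7. The free energy

In this section $h=h_c+\delta$ and $N=\delta^{-1/2}$.

### Upper bound

Fix $t<\pi/\kappa$ and $p>\max(0,-\ell(t))$, and let $n=\lfloor Nt\rfloor$. By (6.2), $G_n(-p/N)\to1$. So for large $N$ we have $m_n(s)\le1$ for some $s>0$, and hence $\mathbb E\log A_n\le0$. By (1.2), $F(h)\le C2^{-n}$. Therefore
$$\liminf_{N\to\infty}\,-N^{-1}\log_2F(h_c+N^{-2})\ge\pi/\kappa.\tag{7.1}$$

### A finite-size criterion for the toy model

For the recursion (1.1) started from an integrable $J_0=J$, let
$$f(J)=\lim_k2^{-k}\,\mathbb EJ_k=\sup_k2^{-k}(\mathbb EJ_k-1).$$
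The two expressions agree because $\mathbb EJ_{k+1}-1\ge2(\mathbb EJ_k-1)$. The functional $f$ is monotone for the stochastic order, and $f(J_0)=2^{-k}f(J_k)$.

**Lemma 9.** There is an absolute constant $c>0$ with the following property. If $L\ge16$ is a power of $2$ and $\mathbb E[2^{J\wedge2L};\,J>L]\ge2^{10}/L$, then $f(J)\ge c\,2^{-8L}$.

*Proof.* Call $\varrho_k(j)=2^j\,\mathbb P(J_k=j)$ the *weight* of $j\ge1$ at time $k\ge0$. Then
$$\varrho_{k+1}(j)=\mathbb P(J_k=0)\,\varrho_k(j+1)+\frac12\sum_{i=1}^j\varrho_k(i)\,\varrho_k(j+1-i).\tag{7.2}$$
By monotonicity we may at any time *thin* the law, that is, move probability to $0$. Replacing $J$ by $J\wedge2L$ and thinning, we may assume

$(\ast_L)$ all the weight lies in $(L,2L]$, and its total is $2^{10}/L$.

For $L\ge32$ we show how to pass from $(\ast_L)$ to $(\ast_{L/2})$ in at most $4L$ steps.

Note first that if all the initial weight lies above $a$ and totals at most $2^{12}/L$, then $\mathbb P(J_i>0)\le2^{i-a}\,2^{12}/L$. Hence
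$$\prod_{0\le i<a-L/2}\mathbb P(J_i=0)\ge1/2.\tag{7.3}$$

Start from $(\ast_L)$ and run $L/2$ steps. By (7.2) and (7.3), at each time $k<L/2$ the interval $(L-k,2L-k]$ has weight at least $2^9/L$. So the quadratic term in (7.2) creates weight at least $\frac12(2^9/L)^2$ at that step. At time $L/2$, at least half of this weight remains, and it lies in $(3L/2-k,\,7L/2-k]\subset(L,4L]$. Summing over $k$, the interval $(L,4L]$ has weight at least $2^{15}/L$.

Divide $(L,4L]$ into six intervals of length $L/2$. One of them, $(a,a+L/2]$, has weight at least $2^{12}/L$. Thin so that exactly this much weight remains, all of it in that interval. Then run $a-L/2\le3L$ further steps. By (7.2) and (7.3), the interval $(L/2,L]$ now has weight at least $2^{11}/L$. Thinning gives $(\ast_{L/2})$.

Iterating, we reach $(\ast_{16})$ in at most $8L$ steps. The laws satisfying $(\ast_{16})$ form a compact set. On this set $\mathbb E[(J-1)2^J]>0$, so $f>0$ by [CEGM]. As a supremum of continuous functions, $f$ is lower semicontinuous there, so it has a positive minimum. ∎

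### Comparison with the pinning model

Let $\vartheta_k=\prod_{j\ge k}r_j\in(0,1]$ and $Y_k=\vartheta_k(R_k-r_k)\ge0$. Since $\vartheta_{k+1}r_k=\vartheta_k$ and $\vartheta_{k+1}\ge\vartheta_k^2$,
$$Y_{k+1}\ge(Y_k+Y_k'+Y_kY_k')/B .$$
So $\hat J_k=\lfloor\log_B\max(Y_k,1)\rfloor$ satisfies $\hat J_{k+1}\ge(\hat J_k+\hat J_k'-1)^+$. Also $\hat J_k\le Z_k^+\le Z_k+1$. It follows that
$$F(h)\ge(\log B)\,2^{-n}f(\hat J_n).\tag{7.4}$$

For large $n$ we have $\vartheta_n(B-1)\ge1$. Then $R_n\ge B$ implies $Y_n\ge R_n/B$, and so $\hat J_n\ge Z_n-2$ in all cases. Therefore
$$\mathbb E[2^{\hat J_n\wedge2L};\,\hat J_n>L]\ge\tfrac14\,\mathbb E[2^{Z_n\wedge2L};\,Z_n>L+2]\ge\tfrac14\,\Gamma_n\big((L+2,2L]\big).\tag{7.5}$$

### Lower bound

Fix $t\in(\pi/(2\kappa),\pi/\kappa)$, so that $\ell=\ell(t)<0$, and let $n=\lfloor Nt\rfloor$. By (6.1), (6.2) and the continuity theorem for Laplace transforms of positive measures,
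$$N\,\Gamma_n\big((0,Nx]\big)\longrightarrow(\ell^2+4\kappa^2)\int_0^xe^{|\ell|y}\,dy,$$
locally uniformly in $x\ge0$.

Let $L$ be the power of $2$ in $[100N/|\ell|,\,200N/|\ell|)$. The limiting density is at least $\ell^2$, so
$$\liminf_{N\to\infty}L\,\Gamma_n\big((L+2,2L]\big)\ge10^4>4\cdot2^{10}.$$
By (7.5), Lemma 9 and (7.4), $F(h)\ge c\,2^{-n-8L}$ for large $N$. Hence
$$\limsup_{N\to\infty}\,-N^{-1}\log_2F(h_c+N^{-2})\le t+\frac{1600}{|\ell(t)|}.$$
The right side tends to $\pi/\kappa$ as $t\uparrow\pi/\kappa$. Together with (7.1), this proves
$$\lim_{\delta\downarrow0}\sqrt\delta\,\log F(h_c+\delta)=-\frac{\pi\log2}\kappa .$$
The other assertions of Theorem 1(II) follow from Propositions 4, 5 and 8. ∎

## 8. Proof of Theorem 2(b)

Take $h=h_a$ and put $x=((B-1)/B)^s$. For $1<s\le2$ the function $\phi_s$ is concave on $(0,\infty)$, and $\mathbb EW_n=((B-1)/B)^2$. By Jensen's inequality, for all $n\ge0$,
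$$m_{n+1}(s)\le m_n(s)^2+x-x^2 .$$
The hypothesis says that $m_0(s)\le1-x$, and the inequality above preserves this bound. So $(R_n)$ is bounded in $L^s$. Since $\mathbb ER_n=B-1>1$, it cannot converge to $1$ in probability.

If $h_c>h_a$, however, Theorem 1(II) and $r_n\le R_n(h_a)\le R_n(h_c)$ would force this convergence. Hence $h_c=h_a$. ∎
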